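\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\oz}{\bar z}
\newcommand{\vp}{\varphi}
\newcommand{\im}{\operatorname{Im}}

\title{On natural Hamiltonian systems on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that on the two dimensional torus, with any smooth metric and any nonconstant potential, a nontrivial first integral polynomial in the momenta can exist only if there is one of degree one or two.
\end{abstract}

\section{Introduction}

A Riemannian metric $g$ and a real function $V$ on a manifold $M$, both $C^\infty$, determine a natural Hamiltonian $H=|p|_g^2/2+V$ on $T^*M$. A polynomial integral of $H$ is a smooth real function on $T^*M$ that is a polynomial on each fiber and Poisson commutes with $H$. It is trivial if it is a polynomial of $H$. We will prove the following.

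\begin{thm}\label{main}
Let $M$ be a two dimensional torus and $V$ nonconstant. If $H$ has a nontrivial polynomial integral, then it has one of degree $1$ or $2$. If it has a polynomial integral of odd degree, then it has one of degree $1$.
\end{thm}

Both degrees occur. If
\begin{equation}\label{sep}
g=\Lambda(dx^2+dy^2),\qquad \Lambda=\Lambda_1(x)+\Lambda_2(y),\qquad \Lambda V=W_1(x)+W_2(y),
\end{equation}
then $p_1^2+2W_1-2\Lambda_1H$ is an integral, $p_1$ being the momentum conjugate to $x$. When $\Lambda$ and $V$ are independent of $x$, so is $p_1$ itself. Theorem \ref{precise} will show that there are no other examples, even if integrals are only given on infinitely many energy levels, and it will list all polynomial integrals.

Theorem \ref{main} is Conjecture 3.3 in the problem list of Bolsinov, Matveev, Miranda, and Tabachnikov \cite{BMMT}, where it is noted to be open already in degrees 3 and 4. The earlier work that we know of mostly assumes that $g$ is flat (Conjecture 3.4 in the same list). In that case Kozlov and Treshchev \cite{KT} treated potentials that are trigonometric polynomials. Bialy \cite{B}, Denisova--Kozlov--Treschev \cite{DKT} and Agapov--Aleksandrov \cite{AA} treated degrees up to 4, and Mironov \cite{M} degree 5 for analytic $V$. Kozlov and Denisova \cite{KD} dealt with geodesic flows whose conformal factor is a trigonometric polynomial, and Agapov and Valyuzhenich \cite{AV} with analytic magnetic flows. Our theorem restricts neither the metric nor the degree, and needs no analyticity. It makes no claim about constant potentials.

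One step of the proof has a parallel in Lempert's paper \cite{L} on Riemannian submersions. There an involutive structure on a manifold of geodesics is pushed forward to a complex structure on a quotient. The main work is to show that the result does not depend on the point chosen in a fiber, and this is done with meromorphic functions along complexified geodesics. We use no theorem from \cite{L}, but we carry out the same kind of quotient construction on the complexified energy levels of $H$. The quotient will be a Riemann surface. That it exists amounts to saying that a certain rational function of the momentum has poles only in real directions.

For energies above $\max V$ our involutive structure is the one behind the transport twistor space of Bohr and Paternain \cite{BP}, see also LeBrun and Mason \cite{LM}. The restriction on the poles then extends a result of Bialy and Mironov \cite{BM2}, that for geodesic flows with cubic or quartic integrals the complex Riemann invariants are constant. The potential enters through the observation that the construction works for \emph{all} real energies, across the curves where the velocity vanishes and over the region that the motion cannot reach. This forces the directions of the poles to be independent of the energy.

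Section 2 contains the quotient construction. In Section 3 we fix a high energy and study the closed curves on $M$ that the poles trace out. In Section 4 we let the energy vary, and in Section 5 we deduce the theorem.

\section{Involutive structures on energy levels}

By uniformization $M=\bC/\Gamma$ and $g=\Lambda|dz|^2$, $z=x+iy$. For a covector $p_1dx+p_2dy$ put $P=p_1+ip_2$, $Q=p_1-ip_2$, and for $E\in\bR$ let
\[u=u(z,E)=2\Lambda(E-V).\]
The level $H=E$ has the equation $PQ=u$. Along it the Hamiltonian vector field is $1/\Lambda$ times $P\partial_z+Q\partial_{\oz}+u_{\oz}\partial_P+u_z\partial_Q$. We allow the momenta to be complex and eliminate $Q=u/P$. This field then becomes the complex vector field
\[X=P\partial_z+\frac uP\,\partial_{\oz}+u_{\oz}\,\partial_P\qquad\text{on } M\times(\bC\setminus\{0\}).\]

Let $I$ be a nontrivial polynomial integral. Its even and odd parts in $p$ are integrals, so we may assume that $I$ is even or odd. On the level $H=E$ it is equal to
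\begin{equation}\label{F}
F=f_0+\sum_{n=1}^m\big(f_nP^n+\bar f_nQ^n\big),\qquad Q=u/P.
\end{equation}
Here the $f_n(z,E)$ are polynomials in $E$ with smooth coefficients, $f_0$ is real, $f_m\not\equiv0$, and only $n\equiv m \bmod 2$ occur. The equation $XF=0$ holds when $|P|^2=u$ and $E>\max V$, hence for all $P$ and $E$. The positive powers of $P$ in it give
\begin{equation}\label{rec}
\partial_zf_n+u\,\partial_{\oz}f_{n+2}+(n+2)u_{\oz}f_{n+2}=0,\qquad n\ge0.
\end{equation}
In particular $f_m=q(E)$ does not depend on $z$, as Kolokoltsov observed \cite{K}. Since $I$ is nontrivial, $m\ge1$. We keep $I$ and $F$ fixed until Section 5, and write $d_z$ for the differential along $M$, the other variables being held constant.

\begin{defn}
An involutive structure on a manifold is a subbundle of its complexified tangent bundle whose sections are closed under the Lie bracket. The involutive structure of energy $E$ is the one spanned by the commuting fields $X$ and $\partial_{\bar P}$.
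\end{defn}

This bundle is complementary to its conjugate where $|P|\neq|Q|$. By the Newlander--Nirenberg theorem \cite{NN} it is therefore the bundle of $(0,1)$ vectors of a complex structure on
\[Z=\{(z,P):|P|^2>|u(z)|\}.\]
Note that $u$ is allowed to vanish and to change sign. The fibers $Z_z$ of $Z\to M$ are complex curves with holomorphic coordinate $P$, and $F$ is holomorphic on $Z$.

\begin{prop}\label{quot}
Let $E\in\bR$ and $q(E)\ne0$. There are a set $K=[-R,R]\cup i[-R,R]$ and a closed discrete subset $\Delta$ of $\bC\setminus K$ with the following properties. If $u>0$, one can take $K=[-R,R]$.
\begin{itemize}
\item[(a)] For $c\notin K\cup\Delta$ the roots of $F(z,\cdot)=c$ in $Z_z$ are simple, and they form $m$ disjoint smooth sections of $Z\to M$.
\item[(b)] The form $\chi=-d_zF/F_P$ extends smoothly to all of $Z$, and is holomorphic in $P$.
\end{itemize}
\end{prop}

\begin{proof}
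(a) View $F$ as a continuous function on $\{(z,P,Q):PQ=u,\ |P|\ge|Q|\}$. Where $|P|=|Q|$ we have $Q=\pm\bar P$. By \eqref{F} and the parity of $F$, its values there are real or imaginary, and real if $u>0$. Choose $K$ to contain these values. Then $F:Z\to\bC$ is proper over $\bC\setminus K$. A holomorphic function is locally constant on its critical set, so the critical values outside $K$ form a closed discrete set $\Delta$. Over the connected set $\bC\setminus(K\cup\Delta)$ the map $F$ is a locally trivial fibration by compact complex curves.

If $|c|$ is large, the roots in $Z_z$ are simple and close to the $m$ values of $(c/q)^{1/m}$. Hence $F^{-1}(c)$ consists of $m$ sections, each having intersection number 1 with $Z_z$. By deformation, for any $c\notin K\cup\Delta$ the curve $F^{-1}(c)$ has $m$ components, and each has intersection number 1 with every $Z_z$. Complex curves intersect positively, so each component meets each $Z_z$ at one point, which is a simple root.

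(b) Let $(z_0,P_0)\in Z$. Choose a small closed disc about $P_0$ such that $F_P(z,\cdot)$ has no zero on its boundary when $z$ is near $z_0$. For $z$ in a dense open subset of this neighborhood the number of distinct zeros in the disc is locally constant. There each zero is a smooth function $P_1(z)$, and
\[F=r(z)+(P-P_1(z))^kG\]
with $k\ge2$ and $G$ smooth, holomorphic in $P$, and nonzero at $P_1$. From $XF=0$ we get $P_1r_z+(u/P_1)r_{\oz}=0$. As $|P_1|>|u/P_1|$, the map $r$ is a local diffeomorphism wherever $dr\ne0$. But by (a) its values lie in the nowhere dense set $K\cup\Delta$. Thus $dr=0$, and $d_zF$ vanishes at $P_1$ to order at least $k-1$.

So for a dense set of $z$ the form $\chi$ is holomorphic in the disc, and equal to the Cauchy integral of its boundary values. This integral is smooth in $(z,P)$ for all $z$ near $z_0$, and is the required extension.
\end{proof}

The equation $dP=\chi$ is integrable, since off the zeros of $F_P$ it says $dF=0$. It defines a foliation of $Z$ transverse to the fibers, and $F$ is constant on the leaves. Lifting a path in $M$ to the leaves gives a biholomorphism between open subsets of two fibers, the holonomy of the path. Thus the local leaf spaces are Riemann surfaces, whose complex structure can be read off in any fiber. This is our quotient.

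If $P=\vp(z)$ is a piece of a leaf, then $X$ is tangent to it. (This is clear where $F_P\neq0$, and follows elsewhere by continuity.) Tangency means
\begin{equation}\label{HJ}
\vp_z=(u/\vp)_{\oz},
\end{equation}
that is, the form $\alpha=p_1dx+p_2dy=(P\,d\oz+Q\,dz)/2$ is closed on the leaves. For large $\lambda\in\bC$ there is a compact leaf $P=\vp(z,\lambda)$ on which $F=q\lambda^m$, such that $\vp=\lambda+O(1/\lambda)$ is odd and holomorphic in $\lambda$. We call these the large leaves. The period of $\alpha$ on such a leaf, over a loop of class $\gamma\in\Gamma$, is
\begin{equation}\label{per}
\bar\gamma\lambda/2+O(1/\lambda).
\end{equation}

\section{Caustics}

In this section $E>\max V$ and $q(E)\ne0$. Put $\rho=\sqrt u$ and $P=\rho w$, $w=e^{i\theta}$. From now on, unless $P$ is mentioned, we regard $F$ as a function of $(z,\theta)$ or $(z,w)$. It is a real trigonometric polynomial in $\theta$, and $Z=M\times D$ with $D=\{|w|>1\}$. The leaves are given by
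\[d\theta=\Omega,\qquad\text{where }\ \Omega=-d_zF/F_\theta,\qquad \chi=P(d\log\rho+i\Omega).\]
Let $e_\theta=(\cos\theta,\sin\theta)$ and $n_\theta=(-\sin\theta,\cos\theta)$. We use these as derivations in $z$ and, through the Euclidean metric, as 1-forms. The equation $XF=0$ reads
\begin{equation}\label{X}
e_\theta F+(n_\theta\log\rho)F_\theta=0.
\end{equation}
Differentiating in $\theta$, we find that at the zeros of $F_\theta$
\begin{equation}\label{X1}
e_\theta F=0,\qquad n_\theta F+e_\theta F_\theta+(n_\theta\log\rho)F_{\theta\theta}=0.
\end{equation}

A \emph{fold} is a point $(z,\theta)$ where $F_\theta=0$ but $d_zF\neq0$. By Proposition \ref{quot}(b) and complex conjugation, $\theta$ is real at a fold. If $(z,\theta)$ is a fold, so is $(z,\theta+\pi)$.

\begin{lem}\label{fold}
At a fold $F_{\theta\theta}\ne0$.
\end{lem}

\begin{proof}
Suppose $F_{\theta\theta}=0$ at a fold $(z_0,\theta_0)$. By \eqref{X1}, $e_{\theta_0}F_\theta=-n_{\theta_0}F\neq0$. Let $k\ge2$ be the order of the zero $\theta_0$ of $F_\theta(z_0,\cdot)$. As $t\to\pm0$,
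\[|t|^{-1}F_\theta\big(z_0+te_{\theta_0},\,\theta_0+|t|^{1/k}\zeta\big)\to a\zeta^k\pm b\]
locally uniformly in $\zeta\in\bC$, with real $a,b\ne0$. For one of the signs the limit has a nonreal zero. Hence $F_\theta$ has zeros with nonreal $\theta$ arbitrarily near $(z_0,\theta_0)$. These would be folds, which is impossible.
\end{proof}

The folds therefore form a surface $\cF\subset M\times S^1$ that projects to $M$ by a local diffeomorphism. The function $r=F|\cF$ has no critical points, and its level curves project to curves tangent to $e_\theta$. If $c$ is a regular value of $F|M\times S^1$, then $r^{-1}(c)$ is compact. We call its components \emph{caustics}. By Sard's theorem they fill a dense open subset of $\cF$. The \emph{class} of an oriented caustic $C$ is $\gamma=\oint_Cdz\in\Gamma$.

Let us say that $(z,E)$ is generic if near it the number of distinct complex zeros of $F_\theta$ is constant, and at each of these zeros $d_zF$ vanishes either identically or nowhere. The generic points form a dense open set. By Baire's theorem we can fix an energy $E_0$ such that
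\[M_0=\{z:(z,E_0)\text{ is generic}\}\]
is dense in $M$. Unless we say otherwise, folds and caustics will be those of energy $E_0$.

Near a generic point let $\theta_1,\dots,\theta_\nu$ be the folds modulo $\pi$, where $\nu\geq0$. We write $e_j,n_j$ for $e_{\theta_j},n_{\theta_j}$. The next lemma expresses, in the manner of Gibbons and Tsarev \cite{GT}, the fact that the critical values of $F$ are Riemann invariants \cite{BM1}.

\begin{lem}\label{GT}
Near a generic point $\Omega=\sum_j\omega_j\cot(\theta-\theta_j)$, where $\omega_j=k_jn_j\neq0$ and
\begin{gather}
\sum_j\omega_j=d\log\rho,\label{A}\\
k_j=n_j\log\rho-e_j\theta_j,\label{B}\\
d\omega_j=2\sum_{l\ne j}\frac{\omega_j\wedge\omega_l}{\sin^2(\theta_j-\theta_l)}.\label{C}
\end{gather}
\end{lem}

\begin{proof}
The form $\Omega$ is a rational function of $w^2$, real for real $\theta$, and it tends to $i\,d\log\rho$ as $w\to\infty$. At a zero of $F_\theta$ of locally constant order and locally constant critical value it has no pole, as in the proof of Proposition \ref{quot}. At a fold it has a simple pole, with residue $\omega_j=-d_zF/F_{\theta\theta}$. Since $\cot(\theta-\theta_j)\to i$ as $w\to\infty$, the partial fraction expansion and \eqref{A} follow. Differentiating $F_\theta(z,\theta_j(z))=0$ gives $e_jF_\theta=-F_{\theta\theta}\,e_j\theta_j$, so \eqref{X1} implies $\omega_j=k_jn_j$ and \eqref{B}. Finally, \eqref{C} is the residue at $\theta_j$ of the integrability condition $d_z\Omega+\Omega\wedge\Omega_\theta=0$.
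\end{proof}

Equation \eqref{B} and $k_j\neq0$ hold at every fold, generic or not, by the same computation.

\begin{lem}\label{even}
Let $\theta_0$ be a constant. Suppose that for $z$ in an open set $\Omega(z,\theta_0+t)$ is odd in $t$ and has a simple pole at $t=0$. Then for these $z$ the function $F(z,\theta_0+t)$ is even in $t$, and $F(z,\cdot)$ is real on the ray $\arg w=\theta_0$.
\end{lem}

\begin{proof}
The function $G=F(z,\theta_0+t)-F(z,\theta_0-t)$ satisfies $d_zG+G_t\,\Omega=0$. If $G\not\equiv0$, let $a(z)t^n$, $n\ge1$, be the first term of its Taylor series that does not vanish identically. The coefficient of $t^{n-2}$ in the equation is $na$ times the residue of $\Omega$, a contradiction. So $G=0$. For real $t$ we then have $F(z,\theta_0+it)=F(z,\theta_0-it)=\overline{F(z,\theta_0+it)}$.
\end{proof}

To find the class of a caustic we look at the set $\{w\ne0:\im F(z,w)=0\}$. It is a finite graph made of regular analytic curves, which cross at the critical points of $F(z,\cdot)$. One of these curves is the unit circle. It is crossed at a fold by exactly one other curve, which we follow into $D$, going straight ahead at all crossings. By the maximum principle for $\im F$, this curve $\ell\subset D$ can meet neither itself nor the circle again. So it runs to infinity, with $\arg w$ tending to a limit $\vartheta$ such that $qe^{im\vartheta}\in\bR$. For given $z$, the angle $\vartheta$ determines $\ell$ and hence the fold. Adding $\pi$ to the fold adds $\pi$ to $\vartheta$.

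\begin{lem}\label{class}
Along a caustic $C$ the angle $\vartheta$ is constant, and the class $\gamma$ of $C$ is a nonzero real multiple of $e^{i\vartheta}$. On the large leaves with $\arg\lambda=\vartheta$ the period of $\alpha$ over $\gamma$ is real.
\end{lem}

\begin{proof}
By Lemma \ref{fold}, near $C$ we can write $F=r\pm s^2$. Here $r$ is the critical value at the nearby fold, and $s$ is a holomorphic coordinate on the fibers, real for real $\theta$, with $s_\theta>0$ at the fold. So $D$ corresponds to $\im s<0$, and $\ell$ starts along the negative imaginary axis.

Let $t\mapsto z(t)$ be the projection of $C$, and $\ell_t$ the curves attached to its points. Since $r$ is constant on $C$, holonomy along $z(t)$ is defined on a small half disc $\{|s|<\varepsilon,\ \im s<0\}$ and preserves $s$. It is also defined near $w=\infty$, where it preserves $\lambda$. The rest of $\ell_t$ is a compact subset of $D$. Hence for $t'$ near $t$ holonomy from $t$ to $t'$ is defined on a neighborhood of $\ell_t$. It is biholomorphic and preserves $F$, so it maps $\ell_t$ onto $\ell_{t'}$. It follows that $\vartheta$ is constant, and that holonomy around all of $C$ is defined on a neighborhood of $\ell_0$. For $w$ in this neighborhood let $a(w)$ be the integral of $\alpha$ over the lift of $z(t)$ that starts at $w$. This is a holomorphic function.

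Take $w\in\ell_0$ close to the fold, let $c=r|C$, and let $c'=F(z(0),w)$. The level curves of $r$ near $C$ are closed. Over the annulus where $r$ is between $c$ and $c'$, the equation $s=-i|c'-r|^{1/2}$ defines a piece of the leaf through $w$. It extends continuously to the curve $C'=\{r=c'\}\subset\cF$. As $\alpha$ is closed on the leaf,
\[a(w)=\oint_{C'}\alpha=\pm\oint_{C'}\rho\,|dz|\in\bR\setminus\{0\}.\]
By analytic continuation $a$ is real on all of $\ell_0$, and not identically zero near infinity. But there $a$ is the period over $\gamma$ on a large leaf. Thus $\gamma\neq0$, and $\bar\gamma e^{i\vartheta}\in\bR$ by \eqref{per}.
\end{proof}

\begin{prop}\label{axes}
If the class of every caustic is real or imaginary, then $\theta\in(\pi/2)\bZ$ at every fold.
\end{prop}

\begin{proof}
By density it suffices to consider folds on caustics. Suppose first that all classes are parallel. By Lemma \ref{class} only one value of $\vartheta$ occurs modulo $\pi$. So $\nu\le1$ on a dense subset of $M_0$, hence on $M_0$. Then \eqref{A} and \eqref{B} give $e_1\theta_1=0$. The caustics therefore project to closed straight lines, whose direction $e_\theta$ is that of their class.

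Now let there be caustics of classes $\gamma_1\in\bR$ and $\gamma_2\in i\bR$. Then $q$ and $qi^m$ are real, so $m$ is even. Let $B$ be the set of compact leaves on which $F\notin K\cup\Delta\cup\bar\Delta$, the bar denoting conjugation. We view them as functions $b:M\to D$, and write $a_j(b)$ for the period of $\alpha$ over $\gamma_j$. The leaves on which $F$ is bounded by a given constant are uniformly bounded and equicontinuous, because they are continuous selections of roots of polynomials whose coefficients are uniformly continuous and whose leading coefficient is bounded away from 0. Let $B^*$ be the set of uniform limits of elements of $B$. The value of $F$ and the periods extend continuously to $B^*$. We need two facts.

(i) \emph{If $b,b'\in B^*$ and $a_j(b)=a_j(b')$ for one $j$, then $b=b'$ wherever $|b|>1$.}

Indeed, the difference of the forms $\alpha$ on $b$ and $b'$ is $\beta=\rho(b-b')(d\oz-dz/(bb'))/2$, so
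\[4\,\beta\wedge\bar\beta=\rho^2|b-b'|^2\big(1-|bb'|^{-2}\big)\,d\oz\wedge dz.\]
The integral of the left side over $M$ depends only on the periods of $\beta$, and vanishes if one of them does. On the right the coefficient is nonnegative, so it must vanish everywhere.

(ii) \emph{Let $b\in B^*$, and let the value $c$ of $F$ on $b$ be a regular value of $F|M\times S^1$. If $z$ is a boundary point of $\{|b|>1\}$, then $(z,b(z))$ lies on a caustic, and $a_j(b)$ is real for that $j$ for which $\gamma_j$ is parallel to its class.}

Indeed, a simple root of $F=c$ on the unit circle stays on the circle when $z$ is perturbed. So $b(z)$ is a multiple root, and $(z,b(z))$ is on a caustic $C$. Over the projection of $C$ the fold is the only root in its vicinity. By continuity the graph of $b$ contains all of $C$, and $\oint_C\alpha$ is real.

On the large leaves Lemma \ref{class} and Schwarz reflection give $a_1(\bar\lambda)=\overline{a_1(\lambda)}$ and $a_2(-\bar\lambda)=\overline{a_2(\lambda)}$. Also, $a_2$ is odd. Thus the map $\sigma:\lambda\mapsto\bar\lambda$ satisfies
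\begin{equation}\label{sigma}
F\circ\sigma=\bar F,\qquad a_1\circ\sigma=\bar a_1,\qquad a_2\circ\sigma=-\bar a_2.
\end{equation}
Now $B$ is a covering of the connected set $\bC\setminus(K\cup\Delta\cup\bar\Delta)$. So $\sigma$ can be continued, together with \eqref{sigma}, to every point of $B$, and by (i) the continuation is single valued. Fix $z$. The map $b\mapsto b(z)$ turns $\sigma$ into an antiholomorphic involution $\sigma_z$ of a dense open subset of $D$. We will extend it to $D$.

Let $w_0\in D$ be such that $c=F(z,w_0)$ is real and a regular value of both $F|M\times S^1$ and $F|Z$. These points are dense in $\{w\in D:\im F(z,w)=0\}$. We claim that $\sigma_z$ has a limit at $w_0$. Take two sequences in its domain that tend to $w_0$. Passing to subsequences, the corresponding leaves converge to $b_+,b_-\in B^*$ and their images under $\sigma$ to $b'_+,b'_-\in B^*$. We must show $b'_+(z)=b'_-(z)$.

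By Proposition \ref{quot}(b) all roots of $F=c$ in $Z$ are simple. Hence $b_+=b_-$ on the component $O$ of $\{|b_+|>1\}$ that contains $z$. If $a_1(b_+)$ and $a_1(b_-)$ are both real, then \eqref{sigma} and (i) give $b'_\pm(z)=b_\pm(z)=w_0$. If $a_2(b_+)$ and $a_2(b_-)$ are both real, they give $b'_\pm(z)=-b_\pm(z)=-w_0$. By (ii) one of these cases occurs whenever $O\ne M$. In the remaining case $b_+=b_-$ on $M$, and neither period is real. Then $b'_+$ and $b'_-$ have the same periods, and neither is real. So $|b'_+|\not\equiv1$, and by (ii) $|b'_+|>1$ everywhere. Now (i) gives $b'_+=b'_-$, and the claim is proved.

The function $\bar\sigma_z$ is locally bounded and, by \eqref{sigma}, algebraic. Away from finitely many points it can be continued from either side across the curves $\im F(z,\cdot)=0$, and by the claim the two continuations agree. Isolated singularities are removable. Hence $\sigma_z$ extends to an antiholomorphic involution of $D$. As $\sigma_z(w)/\bar w\to1$ at infinity, $\sigma_z(w)=\bar w$. So the even function $F(z,\cdot)$ is real on both coordinate axes. The curve $\ell$ of a fold on a caustic has $\vartheta\in(\pi/2)\bZ$. It therefore lies on an axis, and $\theta=\vartheta$.
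\end{proof}

\section{Varying the energy}

We now make use of Proposition \ref{quot} for all real $E$, including those near $V(z)$.

\begin{prop}\label{indep}
\begin{itemize}
\item[(a)] The form $\chi$ depends only on $u$, and not on the integral $I$. The coefficients of its Laurent expansion at $P=\infty$ are polynomials in $E$.
\item[(b)] For each $z\in M$ there is a finite set of directions $\theta$ that contains the poles of $\Omega(z,\cdot)$ for all $E>\max V$ with $q(E)\neq0$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $q(E)\neq0$. Reparametrize the large leaves, taking for the new $\lambda$ the mean value of $\vp$ over $M$. Then
\[\vp=\lambda+\sum_{n\ge1}\vp_n(z)\lambda^{1-2n},\]
where each $\vp_n$ has mean zero. By \eqref{HJ}, $\partial_z\vp_n=\partial_{\oz}(u\Phi_n)$, with $\Phi_n$ a universal polynomial in $\vp_1,\dots,\vp_{n-1}$. The operator $\partial_z$ is bijective on smooth functions of mean zero. So by induction $\vp_n$ is determined by $u$, and is a polynomial in $E$. Since $\chi(z,\vp)=d_z\vp$, inverting the series for $\vp$ gives the same conclusion for the Laurent coefficients of $\chi$. These determine $\chi$, which is rational in $P$.

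(b) Fix $z$ and put $t=P^{-2}$. A component $S$ of $P\chi$ is a rational function of $t$ and $E$, and by (a) it belongs to the ring $\bC[E][[t]]$. Write $S=A/L$ with coprime $A,L\in\bC(E)[t]$ and $L(0)=1$.

By Fatou's lemma on rational power series, $L\in\bC[E][t]$. Let us recall the proof. Write $L=L_1/c_1$ with $L_1\in\bC[E][t]$ primitive and $c_1=L_1(0)$. B\'ezout's identity shows that $L_1S_1=c$ for some $S_1\in\bC[E][[t]]$ and some nonzero $c\in\bC[E]$. Any linear factor of $c$ divides $S_1$, since $L_1$ does not vanish identically at its root. Cancelling these factors one by one, we see that $L_1$ is a unit in $\bC[E][[t]]$. So $c_1$ is constant.

It follows that $A=LS$ also has coefficients in $\bC[E]$. For all but finitely many real $E$ the fraction $A/L$ stays reduced. Then $L=\prod_j(1-P_j^2t)$, where the $P_j$ are poles of $\chi$. By Proposition \ref{quot}(b), $|P_j|^2\le|u|$. So if $L=\sum L_n(E)t^n$, then
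\[|L_n(E)|\le\text{const}\,|E-V(z)|^n\]
for all but finitely many real $E$. A polynomial with this property is a constant multiple of $u^n$. Therefore $L$ is a polynomial in $ut=w^{-2}$ whose coefficients do not depend on $E$. Its zeros, for the two components of $\chi$, provide the finite set.
\end{proof}

A fold is a pole of $\Omega$ and, by Lemma \ref{fold}, depends continuously on $E$. So locally the folds do not depend on $E$ at all. By \eqref{B}, on $M_0$ and for $E$ near $E_0$,
\begin{equation}\label{split}
\omega_j=\omega_j^\infty+\frac{\tau_j}{E-V},\qquad \omega_j^\infty=\Big(\frac12n_j\log\Lambda-e_j\theta_j\Big)n_j,\qquad \tau_j=-\frac12(n_jV)\,n_j.
\end{equation}
We use this formula to define $\omega_j$ for all $E\ne V$. Equations \eqref{A} and \eqref{C} are rational in $E$, and so they remain valid. In particular
\begin{equation}\label{tau}
\sum_j\tau_j=-dV/2.
\end{equation}

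\begin{lem}\label{two}
At a point of $M_0$ where $dV\ne0$, either $\nu=1$, or $\nu=2$, $\theta_2\equiv\theta_1+\pi/2\bmod\pi$, and $\theta_1$ is locally constant.
\end{lem}

\begin{proof}
Given such a point, rotate the coordinate so that there $-dV/2=N\,dy$, $N>0$. Then $\tau_j=N\cos\theta_j\,n_j$, and \eqref{tau} says
\begin{equation}\label{frame}
\sum_j\cos^2\theta_j=1,\qquad\sum_j\sin\theta_j\cos\theta_j=0.
\end{equation}
Note that $n_j\wedge n_l=\sin(\theta_l-\theta_j)\,dx\wedge dy$.

We first show that no $\tau_j$ can vanish on an open set where $dV\neq0$. At a point of such a set we could take $\theta_j=\pi/2$, and $\omega_j^\infty=\omega_j\neq0$. The coefficient of $(E-V)^{-1}$ in \eqref{C} would give
\[0=\sum_{l\ne j}\frac{\cos\theta_l}{\sin(\theta_l-\pi/2)}=-(\nu-1).\]
But $\nu=1$ and $\theta_j=\pi/2$ contradict \eqref{frame}.

So on a dense open subset all $\tau_j\neq0$. There the coefficient of $(E-V)^{-2}$ in \eqref{C},
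\[dV\wedge\tau_j=2\sum_{l\ne j}\frac{\tau_j\wedge\tau_l}{\sin^2(\theta_j-\theta_l)},\qquad\text{reduces to}\qquad \sin\theta_j=\sum_{l\ne j}\frac{\cos\theta_l}{\sin(\theta_j-\theta_l)}.\]
Multiply by $\sin\theta_j$ and sum over $j$. On the left we get $\nu-1$, by \eqref{frame}. On the right each pair $\{j,l\}$ contributes 1. Thus $\nu-1=\nu(\nu-1)/2$, and $\nu$ is 1 or 2. If $\nu=2$, then \eqref{frame} means $e^{2i\theta_1}+e^{2i\theta_2}=0$, so the two directions are perpendicular. These conclusions extend by continuity to all points of $M_0$ where $dV\neq0$.

When $\nu=2$, equation \eqref{A} now gives $k_j=n_j\log\rho$. By \eqref{B}, $e_1\theta_1=e_2\theta_2=0$. As $d\theta_1=d\theta_2$, both vanish.
\end{proof}

\begin{lem}\label{cross}
If the classes of two caustics are neither parallel nor perpendicular, then their projections meet, and $dV=0$ at all common points.
\end{lem}

\begin{proof}
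Closed curves on $M$ with independent classes intersect. Let $z$ be a common point. By Lemma \ref{class} the angles $\vartheta_1,\vartheta_2$ of the two folds over $z$ differ modulo $\pi$, hence so do the folds $\theta_1,\theta_2$. Both folds persist near $z$. Suppose $dV(z)\neq0$. By Lemma \ref{two}, at nearby points of $M_0$ they are the only folds modulo $\pi$, and they are locally constant and perpendicular. There
\[\Omega=\omega_1\cot(\theta-\theta_1)-\omega_2\tan(\theta-\theta_1).\]
By Lemma \ref{even}, $F$ is real on the rays $\arg w=\theta_1,\theta_2$. By continuity the same holds over $z$, whence $\vartheta_j=\theta_j$. So the classes are perpendicular, contrary to assumption.
\end{proof}

On $\cF$ we may regard $\theta$ locally as a function of $z$. For $E\in\bR$ define smooth functions on $\cF$ by
\[h_E=(E-V)\Big(\frac12n_\theta\log\Lambda-e_\theta\theta\Big)-\frac12n_\theta V,\qquad \kappa_E=h_E/h_{E_0}.\]
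The quotient makes sense, because $h_{E_0}$ is $E_0-V$ times the nonzero quantity \eqref{B}. Over $M_0$ we have $(E-V)\omega_j=h_En_j$ at the $j$th fold. Over a point where $dV=0$,
\begin{equation}\label{kappa}
\kappa_E=(E-V)/(E_0-V).
\end{equation}

\begin{lem}\label{transport}
For every $E$ the function $\kappa_E$ is constant along each caustic.
\end{lem}

\begin{proof}
We work over $M_0$, and put $\eta_j(E)=(E-V)\omega_j$. By \eqref{C} and \eqref{split},
\[
d\eta_j=\eta_j\wedge\sum_{l\ne j}\frac{2\omega_l^\infty}{\sin^2(\theta_j-\theta_l)}+\omega_j\wedge\Big(dV+\sum_{l\ne j}\frac{2\tau_l}{\sin^2(\theta_j-\theta_l)}\Big).
\]
The last term vanishes. Where $dV=0$, this is because all $\tau_l=0$. Elsewhere the denominators are 1 by Lemma \ref{two}, and by \eqref{tau} the expression in parentheses is $-2\tau_j$, a multiple of $n_j$. Thus $d\eta_j=\eta_j\wedge\beta_j$, with $\beta_j$ independent of $E$. Substituting $\eta_j(E)=\kappa_E\,\eta_j(E_0)$ we obtain $d\kappa_E\wedge n_j=0$, that is, $e_j\kappa_E=0$. By continuity $e_\theta\kappa_E=0$ on all of $\cF$.
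\end{proof}

\section{Potentials and separation of variables}

We can now prove a sharper form of Theorem \ref{main}.

\begin{thm}\label{precise}
Let $g$ be a smooth metric and $V$ a smooth nonconstant function on a two dimensional torus. Suppose that for infinitely many $E>\max V$ the flow on the level $H=E$ has a nonconstant smooth integral that is polynomial in the momenta, of degree bounded independently of $E$. Then \eqref{sep} holds in a suitable conformal coordinate, in which $\Lambda$ and $V$ are not both independent of $y$. The polynomial integrals of $H$ are exactly the polynomials in $H$ and $J$, where $J=p_1$ if $\Lambda$ and $V$ are independent of $x$, and $J=p_1^2+2W_1-2\Lambda_1H$ otherwise.
\end{thm}

\begin{proof}
First we produce a nontrivial polynomial integral. Let $m$ bound the degrees. An integral on one level has the form \eqref{F}, and we may assume that $f_0$ has mean zero. By \eqref{rec} it is determined by the mean values $c\in\bC^m$ of $f_1,\dots,f_m$, and $c\ne0$ if it is nonconstant.

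For arbitrary $c$ and $E$ define $f_m,f_{m-1},\dots,f_0$ in turn, with these mean values, by solving \eqref{rec} up to an additive constant. Replace $f_0$ by its real part, and form $F$. Then $c\mapsto XF$ is a real linear map that depends polynomially on $E$. It has a nonzero kernel for infinitely many $E$, hence it annihilates a nonzero polynomial vector $c(E)$. Substituting $H$ for $E$ in the corresponding $F$ gives a nontrivial polynomial integral. So the previous sections apply.

Next we claim that the classes of any two caustics are parallel or perpendicular. Suppose this fails for $C_1$ and $C_2$. By Lemma \ref{cross} their projections meet at a point $z_*$ where $dV=0$. Let $V_*=V(z_*)$. By \eqref{kappa} and Lemma \ref{transport}, $\kappa_{V_*}=0$ on $C_1\cup C_2$.

Let $C$ be any caustic. For $j=1$ or $j=2$ its class is neither parallel nor perpendicular to that of $C_j$. So the projections of $C$ and $C_j$ meet at a point $z$ where $dV=0$. Applying \eqref{kappa} on $C_j$ we find $V(z)=V_*$, and then applying it on $C$ we find $\kappa_{V_*}=0$ on $C$. By density $h_{V_*}=0$ on all of $\cF$. Now \eqref{A}, multiplied by $E-V$, reads
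\[\frac{du(\cdot,E)}{4\Lambda}=\sum_jh_En_j\qquad\text{on }M_0.\]
Hence $u(\cdot,V_*)=2\Lambda(V_*-V)$ is constant. It vanishes at $z_*$, so $V\equiv V_*$. This contradiction proves the claim.

Rotate the coordinate so that all classes are real or imaginary. By Proposition \ref{axes} the only possible folds modulo $\pi$ are $\theta_1=0$ and $\theta_2=\pi/2$. By \eqref{A}, on $M_0$ and for all $E>\max V$,
\[\omega_1=(\log\rho)_y\,dy,\qquad\omega_2=(\log\rho)_x\,dx,\]
where $\omega_j$ is to be read as 0 if the fold $\theta_j$ is absent. Equation \eqref{C} becomes $d\omega_1=2\omega_1\wedge\omega_2$, which is the same as $u_{xy}=0$. Since this holds for all large $E$, we obtain $\Lambda_{xy}=(\Lambda V)_{xy}=0$, and \eqref{sep} follows. The four summands in \eqref{sep} are bounded and change by constants under translations in $\Gamma$, so they are functions on $M$. After a further rotation by $\pi/2$, if necessary, $u_y\not\equiv0$.

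Finally, let $I$ be any nontrivial polynomial integral, even or odd, with $m$ and $q$ as in Section 2. By Proposition \ref{indep}(a) its form $\Omega$ can be computed from $J$, and the result is
\[\Omega=\frac{u_y\cot\theta\,dy-u_x\tan\theta\,dx}{2u}.\]
We apply Lemma \ref{even}, for all but finitely many $E>\max V$, on an open set where $u_y\neq0$. It shows that $q$ is real. If $u_x\not\equiv0$, the same lemma with $\theta_0=\pi/2$ shows that $qi^m$ is real, so $m$ is even. Subtract from $I$ the integral $2^mq(H)J^m$ if $J=p_1$, and $2^mq(H)J^{m/2}$ otherwise. This lowers $m$, and by induction $I$ is a polynomial in $H$ and $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{F} a nontrivial polynomial integral is nonconstant on all but finitely many levels $E>\max V$. So Theorem \ref{precise} applies, and $J$ is a nontrivial integral of degree 1 or 2. If $J$ has degree 2, it is even in the momenta, and then so are all polynomial integrals.
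\end{proof}

One may ask whether the reduction to degrees 1 and 2 survives when a magnetic field is present as well as a nonconstant potential. The proof above does not extend. An integral then need not be even or odd, and over the region $u<0$ the boundary values of $F$ are no longer confined to two lines, as Proposition \ref{quot} required. We leave this question open.

\end{document}
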